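\documentclass[a4paper,12pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}

\begin{document}

\title[The Takeuchi--Mizohata condition]
{The Takeuchi--Mizohata condition \\
and the sharp Gevrey index \\
for Schr\"odinger type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Takeuchi--Mizohata condition, Cauchy problem,
Gevrey class, Almost analytic extension.}
\subjclass[2020]{Primary 35Q41, Secondary 35A01, 35B30}

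\begin{abstract}
We show that in dimension two and higher the Takeuchi--Mizohata
condition does not imply well-posedness of Schr\"odinger type
equations in $L^2$ or in $H^\infty$, and that it implies
well-posedness in the Gevrey class of order $s$ exactly when $s<2$.
We also find the sharp index when the integrals of the first order
coefficient along segments grow like a power of the length.
The positive result rests on microlocal exponential estimates
and needs no decay of the coefficients.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We ask whether a bound on the integrals of the first order coefficient
along straight lines makes the Cauchy problem for a Schr\"odinger type
equation well posed.

Consider the operator
\[
P=\frac12|D|^2+b(x)\cdot D+c(x)
\qquad (x\in\R^n,\ D=-i\partial_x),
\]
whose coefficients are complex valued and bounded with all their
derivatives, and the problem
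\begin{equation}\label{eqn:ivp}
\partial_t u+iPu=0,\qquad u(0)=u_0 .
\end{equation}
By a \emph{solution} on a time interval we mean a distribution solution
which is bounded in time with values in $L^2(\R^n)$. It is then
Lipschitz with values in $H^{-2}$, so the initial condition makes
sense. For $s>1$ and $A>0$ we put
\[
|a|_A=\sup_{\alpha,x}
\frac{|\partial^\alpha a(x)|}{A^{|\alpha|}|\alpha|!^s},
\]
and we write $a\in\mathcal B^s$ if $|a|_A<\infty$ for some $A$.

\vspace*{12pt}

\noindent{\bf Assumption (A)}\enskip
Let $s>1$, $0\le\kappa\le\beta\le1$ and $\kappa<1$.
\begin{itemize}
\item The coefficients $b_1,\dots,b_n,c$ belong to $\mathcal B^s$.
\item There is $C_0>0$ such that
\begin{align*}
\Bigl|\int_0^\ell \im b(x+t\omega)\cdot\omega\,dt\Bigr|
&\le C_0(1+\ell)^\kappa,\\
\Bigl|\int_0^\ell b(x+t\omega)\cdot\omega\,dt\Bigr|
&\le C_0(1+\ell)^\beta
\end{align*}
for all $x\in\R^n$, $\omega\in S^{n-1}$ and $\ell>0$.
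\end{itemize}

\vspace*{12pt}

\noindent{\bf Remark.}\enskip
The second inequality is automatic when $\beta=1$. This is the main
case, in which no integral condition is imposed on $\re b$.

\vspace*{12pt}

The case $\kappa=0$, $\beta=1$ is the Takeuchi--Mizohata condition
\begin{equation}\label{eqn:TM}
\sup_{x,\omega,\ell}
\Bigl|\int_0^\ell \im b(x+t\omega)\cdot\omega\,dt\Bigr|<\infty .
\end{equation}
It goes back to Takeuchi \cite{Ta}. Mizohata \cite{Mi81}, \cite{Mi85}
proved that it is necessary for well-posedness in $L^2$, and
Ichinose \cite{Ic1} proved that
\begin{equation}\label{eqn:I}
\sup_{x,\omega}
\Bigl|\int_0^\ell \im b(x+t\omega)\cdot\omega\,dt\Bigr|
\le C\log(2+\ell)
\end{equation}
is necessary for well-posedness in $H^\infty=\bigcap_j H^j$.
Both conditions are sufficient when $n=1$.

For $n\ge2$ the known sufficient conditions ask for more.
Mizohata \cite{Mi85} and Ichinose \cite{Ic2} assume in addition
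integrability along lines of derivatives of $b$.
Doi \cite{Do} and Kajitani--Baba \cite{KB} assume that $\im b$ decays
at infinity. In \cite{KB} the decay $\im b=O(|x|^{\kappa-1})$,
$0<\kappa<1$, gives well-posedness in the Gevrey classes of order
$s<1/\kappa$. See Dreher \cite{Dr} for necessary conditions in these
classes.

The question whether \eqref{eqn:TM} alone is sufficient gave rise to
the Mizohata--Takeuchi conjecture, a weighted inequality for the
Fourier extension operator. That inequality holds for radial weights;
see Barcel\'o--Ruiz--Vega \cite{BRV}. Cairo \cite{Ca} showed that in
general it fails by a logarithmic factor, and Cairo--Zhang \cite{CZ}
found a power loss for certain hypersurfaces of finite smoothness.
These counterexamples concern the inequality. To our knowledge, the
sufficiency of \eqref{eqn:TM} and \eqref{eqn:I} for the Cauchy problem
itself has not been decided in the literature, whether in $L^2$,
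in $H^\infty$ or in Gevrey classes.

We decide it here in all three settings. The exponential weights in our positive
result are scaled as in Mizuhara's work \cite{Mz} on the Gevrey smoothing
effect, which builds on Jung \cite{Ju} and
Martinez--Nakamura--Sordoni \cite{MNS}. At frequency $N$, a Gevrey
coefficient has an almost analytic extension to a strip of width
$N^{1/s-1}$, with an error so small that energy estimates can be made
with exponential weights of size $\delta N^{1/s}$. We apply this in a
small window around each frequency, after the gauge transformation
along rays of Takeuchi and Mizohata. The time intervals shrink with the
frequency, a device familiar from Strichartz estimates such as
\cite{BGT}.

We write $\|\cdot\|$ for the $L^2$ norm and set
\[
\|u\|_\rho=\|e^{\rho|D|^{1/s}}u\|,\qquad
G^s_\rho=\{u\in L^2:\|u\|_\rho<\infty\},\qquad
G^s=\bigcup_{\rho>0}G^s_\rho .
\]
\begin{definition}\label{def:wp}
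The problem \eqref{eqn:ivp} is well posed in $G^s$ if for all
$\rho,T>0$ there are $\rho',C>0$ with the following property.
For each $u_0\in G^s_\rho$ there is a unique solution on $[-T,T]$,
it belongs to $C^1([-T,T];G^s_{\rho'})$, and
$\|u(t)\|_{\rho'}\le C\|u_0\|_\rho$.
\end{definition}

With the convention $1/0=\infty$, let
\begin{equation}\label{eqn:index}
s_*=\min\Bigl\{\frac{1+\beta}{\beta+\kappa},\
\frac1{\sqrt\kappa}\Bigr\}\in(1,\infty].
\end{equation}
The first number is the minimum if $\kappa\le\beta^2$, and the second
if $\kappa\ge\beta^2$. In particular $s_*=2/(1+\kappa)$ when $\beta=1$.
Our first two theorems say that $s_*$ is the exact threshold.

\begin{theorem}\label{thm:wp}
Let $n\ge1$. If \textup{(A)} holds and $s<s_*$, then
\eqref{eqn:ivp} is well posed in $G^s$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $n\ge2$, let $\kappa,\beta$ be as in \textup{(A)}, and let
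$s_*\le s<\infty$. There exist an operator satisfying \textup{(A)},
with $c=0$, and $u_0\in G^s$ such that \eqref{eqn:ivp} has no solution
on any interval $[0,T]$.
\end{theorem}

When $\kappa=\beta=0$ the problem is well posed in every Gevrey class
allowed by the coefficients. Even then one cannot pass to $H^\infty$.

\begin{theorem}\label{thm:sobolev}
Let $n\ge2$ and $c=0$. There exist a purely imaginary
$b\in\mathcal B^2$ with
\begin{equation}\label{eqn:abs}
\sup_{x,\omega}\int_{-\infty}^{\infty}
|b(x+t\omega)\cdot\omega|\,dt<\infty
\end{equation}
and $u_0\in H^\infty$ such that \eqref{eqn:ivp} has no solution on any
interval $[0,T]$. If $n=2$, the integrand in \eqref{eqn:abs} may be
replaced by $|b(x+t\omega)|$.
\end{theorem}

Condition \eqref{eqn:I} gives the first inequality of (A) for every
$\kappa>0$, and one may take $\beta=\kappa$ when $\re b=0$.
The three theorems therefore answer the original question as follows.

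\begin{corollary}\label{cor:TM}
Let $n\ge2$ and $s>1$. Consider either of the conditions
\eqref{eqn:TM} and \eqref{eqn:I}.
\begin{enumerate}
\item[\textup{(1)}] It implies well-posedness neither in $L^2$ nor in
$H^\infty$, even if $\re b=0$.
\item[\textup{(2)}] For coefficients in $\mathcal B^s$, it implies
well-posedness in $G^s$ if and only if $s<2$.
\item[\textup{(3)}] For coefficients in $\mathcal B^s$ with $\re b=0$,
it implies well-posedness in $G^s$ for every $s$.
\end{enumerate}
\end{corollary}

\noindent{\bf Remark.}\enskip
The counterexamples are made of large thin rings in which $\im b$
amplifies a circulating wave. A straight line sees only a short piece
of a ring. For the first number in \eqref{eqn:index}, the wave is held
in the ring by the magnetic potential $\re b$. For the second, it is
held by an exponentially weak reflection, whose size is that of the
error of the almost analytic extension. In Theorem \ref{thm:sobolev} it
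is held by the amplification itself, an effect known in optics as gain
guiding. Our results are sharp for the class (A); they do not
characterize well-posedness of an individual operator.

\vspace*{12pt}

Section \ref{sec:aae} contains the facts on Gevrey functions that we
need. In Section \ref{sec:mee} we use exponential weights to construct
approximate solutions for short times. Sections \ref{sec:wp},
\ref{sec:sharp} and \ref{sec:sobolev} contain the proofs of the three
theorems. Throughout, $\sigma=1/s$.

\section{Almost analytic extension}\label{sec:aae}

Assumption (A) says nothing about integrals of derivatives of $b$.
We shall recover such information by interpolation.

\begin{lemma}\label{lem:interp}
For every $A>0$ and every integer $N\ge2$ there is $A'>0$ such that
\[
|a|_{A'}\le 2\,(\sup|a|)^{1-1/N}\,|a|_A^{1/N}.
\]
\end{lemma}
\proof
Kolmogorov's inequality \cite{Ko} states that
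\[
\sup|f^{(j)}|\le2(\sup|f|)^{1-j/m}(\sup|f^{(m)}|)^{j/m}
\qquad(0<j<m)
\]
for functions on $\R$. Apply it along lines with $m=Nj$, and use
$(Nj)!\le N^{Nj}j!^N$. For $\omega\in S^{n-1}$ and $j\ge1$ we get
\[
|(\omega\cdot\partial)^ja|
\le2(\sup|a|)^{1-1/N}|a|_A^{1/N}(\sqrt n\,AN^s)^jj!^s ,
\]
and this is clear for $j=0$. By polarization, every partial derivative
of order $j$ is bounded by $j^j/j!\le e^j$ times the right hand side.
\qed

\vspace*{12pt}

We use the extension of Jung \cite{Ju}, in the form given in
\cite[Section 2]{Mz}, but in one direction only and without decay in
$x$. Let $|a|_A<\infty$, $\omega\in S^{n-1}$ and $0<w\le1$. Put
$A_1=\sqrt n\,A$ and
\[
\widetilde a(x,y)=\sum_{j=0}^{N}\frac{(iy)^j}{j!}
(\omega\cdot\partial)^ja(x),
\qquad N=\bigl\lfloor(2A_1w)^{-1/(s-1)}\bigr\rfloor .
\]
This is a substitute for $a(x+iy\omega)$ when $y\in\R$, $|y|\le w$.

\begin{lemma}\label{lem:aae}
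There are $C,c_0>0$, depending only on $n,s,A$, such that for
$|y|\le w$
\[
|\widetilde a|\le2|a|_A,\qquad
|(\partial_y-i\omega\cdot\partial_x)\widetilde a|
\le C\exp(-c_0w^{-1/(s-1)})\,|a|_A .
\]
\end{lemma}
\proof
The $j$th term of the sum is at most
$(A_1wN^{s-1})^j|a|_A\le2^{-j}|a|_A$. Moreover
\[
(\partial_y-i\omega\cdot\partial_x)\widetilde a
=-i\,\frac{(iy)^N}{N!}(\omega\cdot\partial)^{N+1}a ,
\]
which is at most $2^{-N}A_1(N+1)^s|a|_A$ in modulus.
\qed

\vspace*{12pt}

For $k\in\Z^n$, let $\Pi_k$ be the Fourier multiplier by the indicator
function of the cube $Q_k=k+[-\frac12,\frac12)^n$.

\begin{proposition}\label{prop:off}
There are $C,c_1>0$, depending only on $n,s,A$, such that
\[
\|\Pi_{l+k}\,a\,\Pi_l\|\le Ce^{-c_1|k|^\sigma}|a|_A
\qquad(k,l\in\Z^n).
\]
\end{proposition}
\proof
We may suppose $k\ne0$. Choose $\varphi$ so that
$\xi\mapsto\int e^{iz\cdot\xi}\varphi(z)\,dz$ belongs to $C_0^\infty$
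and equals $1$ on $[-2,2]^n$. Then $\varphi$ is entire, and it is
rapidly decreasing with its derivatives in $|\im z|\le1$. Put
\[
h(z)=e^{-ik\cdot z}\varphi(z),\qquad
a_k(x)=\int_{\R^n}a(x+z)h(z)\,dz .
\]
The Fourier transform of $a-a_k$ vanishes near $k+[-1,1]^n$. Hence
$\Pi_{l+k}a\Pi_l=\Pi_{l+k}a_k\Pi_l$, and it is enough to bound
$\sup|a_k|$.

Take $\omega=-k/|k|$ and $w=|k|^{\sigma-1}$. For fixed $x$ let
\[
I(y)=\int_{\R^n}\widetilde a(x+z,y)\,h(z+iy\omega)\,dz
\qquad(0\le y\le w).
\]
Then $I(0)=a_k(x)$ and $\int|h(z+iy\omega)|\,dz\le Ce^{-y|k|}$.
Since $h$ is holomorphic, integration by parts gives
\[
I'(y)=\int_{\R^n}
\bigl((\partial_y-i\omega\cdot\partial_x)\widetilde a\bigr)(x+z,y)\,
h(z+iy\omega)\,dz .
\]
By Lemma \ref{lem:aae},
\[
|I(0)|\le C\bigl(e^{-w|k|}+\exp(-c_0w^{-1/(s-1)})\bigr)|a|_A .
\]
This proves the claim, because $w|k|=w^{-1/(s-1)}=|k|^\sigma$.
\qed

\section{Microlocal exponential estimates}\label{sec:mee}

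In this section and the next we assume (A) and $s<s_*$.

We first fix the scales. If $\beta<\sqrt\kappa$, we replace $\beta$ by
$\sqrt\kappa$. This preserves both (A) and $s_*$, so we may suppose
$\kappa\le\beta^2$. Put $\beta'=1$ if $\beta=1$. Otherwise take
$\beta'\in(\beta,1)$ so close to $\beta$ that
$(\beta'+\kappa)/(1+\beta')<\sigma$. Since $\kappa\le\beta'^2$, we have
$\kappa/\beta'\le(\beta'+\kappa)/(1+\beta')$. Hence there is
$\kappa'>\kappa$ with
\[
\frac{\kappa'}{\beta'}<\sigma,\qquad
\frac{\beta'+\kappa'}{1+\beta'}<\sigma .
\]
For $\lambda\ge1$ we set
\[
L=\lambda^{1/(1+\beta')},\qquad K=L^{\beta'},\qquad M=L^{\kappa'} .
\]
These are positive powers of $\lambda$, and as $\lambda\to\infty$
\begin{equation}\label{eqn:scales}
\lambda=KL,\qquad K^2\le\lambda,\qquad
M=o(K^\sigma),\qquad M=o(\lambda^\sigma/K).
\end{equation}
A wave of frequency $\lambda$ will be followed for a time of order
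$1/K$, during which it travels a distance of order $L$.

Our weights are the functions
\[
\psi_N(\xi)=\min\{N^{\sigma-1}|\xi|,\ |\xi|^\sigma\}\qquad(N\ge1).
\]
They are increasing and concave in $|\xi|$ and vanish at $0$, so that
$|\psi_N(\xi)-\psi_N(\eta)|\le\psi_N(\xi-\eta)$.
The aim of this section is the following statement.

\begin{theorem}\label{thm:short}
There are positive constants
$\varepsilon_0\le1,\delta_1,C_1,c_2,\lambda_1$ with the following
property. Let $k\in\Z^n$, $\lambda\ge\max\{|k|,\lambda_1\}$ and
$\tau=\varepsilon_0/K$. Then there is a $C^1$ family of bounded
operators $E(t):\Pi_kL^2\to H^2$, $0\le t\le\tau$, such that
$E(0)f=f$ and
\begin{align}
\|e^{\delta\psi_\lambda(D-k)}E(t)f\|
&\le\exp\bigl(C_1(M+\delta\lambda^\sigma/K)\bigr)\|f\|,
\label{eqn:short-1}\\
\|e^{\delta\psi_\lambda(D-k)}(\partial_t+iP)E(t)f\|
&\le\exp(-c_2K^\sigma)\|f\|
\label{eqn:short-2}
\end{align}
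for $0\le\delta\le\delta_1$ and $f\in\Pi_kL^2$.
\end{theorem}

We need a lemma on conjugation by the weights. It plays the role of
\cite[Lemma 3.3]{Mz}. Estimates of this kind are standard in Gevrey
calculus, and we include the proof for the sake of the dependence on
$\delta$ and $N$.

\begin{lemma}\label{lem:conj}
There are $\delta_0,C>0$, depending only on $n,s,A$, with the following
property. Let $N\ge1$, $0\le\delta\le\delta_0$, and let $g\ge0$ satisfy
$|g(\xi)-g(\eta)|\le\delta\psi_N(\xi-\eta)$. If $|a|_A<\infty$, then
$a^g=e^{g(D)}ae^{-g(D)}$ is bounded on $L^2$, and
\begin{align}
\|a^g-a\|&\le C\delta N^{\sigma-1}|a|_A,\label{eqn:conj-1}\\
\|e^{g(D)}e^{-ia}e^{-g(D)}\|
&\le\exp\bigl(\sup|\im a|+C\delta N^{\sigma-1}|a|_A\bigr).
\label{eqn:conj-2}
\end{align}
\end{lemma}
\proof
Let $k,l\in\Z^n$, $d=|k-l|+\sqrt n$ and
$p=\delta\min\{N^{\sigma-1}d,d^\sigma\}$. We have $|g-g(l)|\le p$ on
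$Q_k\cup Q_l$, and $a^g$ does not change if $g$ is replaced by
$g-g(l)$. Therefore
\[
\|\Pi_k(a^g-a)\Pi_l\|\le(e^{2p}-1)\|\Pi_ka\Pi_l\|
\le C\delta N^{\sigma-1}d\,
e^{2\delta d^\sigma-c_1|k-l|^\sigma}|a|_A
\]
by Proposition \ref{prop:off}. For $\delta_0=c_1/4$ the right hand side
is summable in $k-l$, and Schur's test gives \eqref{eqn:conj-1}.

The operator in \eqref{eqn:conj-2} is $\exp(-ia^g)$. The self-adjoint
part of $-ia^g$ has norm at most $\sup|\im a|+\|a^g-a\|$, which gives
\eqref{eqn:conj-2}.
\qed

\vspace*{12pt}

\noindent{\it Proof of Theorem \textup{\ref{thm:short}}.}\enskip
All constants below are independent of $k$, $\lambda$ and
$t\in[0,1/K]$. Put $b_t(x)=b(x+tk)$, $c_t(x)=c(x+tk)$ and
\[
\Phi(t,x)=\int_0^tb_{t'}(x)\cdot k\,dt',\qquad
(U_tv)(x)=e^{ik\cdot x-it|k|^2/2}\,v(x-tk).
\]
The operator $U_t$ is unitary, and $g(D-k)U_t=U_tg(D)$ for every
multiplier $g$. A direct computation gives
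\begin{equation}\label{eqn:gauge}
(\partial_t+iP)\,U_te^{-i\Phi}v
=U_te^{-i\Phi}
\Bigl(\partial_t+i\bigl(\tfrac12|D|^2+B\cdot D+V\bigr)\Bigr)v,
\end{equation}
where
\[
B=b_t-\nabla\Phi,\qquad
V=\tfrac12\nabla\Phi\cdot\nabla\Phi+\tfrac i2\Delta\Phi
-b_t\cdot\nabla\Phi+c_t .
\]

The function $\Phi$ is the line integral of $b$ along a segment of
length $t|k|\le L$. By (A), for some fixed $A_0$,
\[
|\Phi|_{A_0}\le CL,\qquad \sup|\Phi|\le CL^\beta,\qquad
\sup|\im\Phi|\le CL^\kappa .
\]
Apply Lemma \ref{lem:interp} to $\Phi$ and to $\im\Phi$, with $N$ large
but fixed. We obtain $|\Phi|_A\le CK$ and $|\im\Phi|_A\le CM$ for some
fixed $A$. After increasing $A$, it follows that
\begin{equation}\label{eqn:BV}
\begin{gathered}
|B|_A\le CK,\qquad |V|_A\le CK^2,\\
\sup|\im B|\le CM,\qquad \sup|\im V|\le CKM .
\end{gathered}
\end{equation}
Let $\delta_0$ be given by Lemma \ref{lem:conj} for this $A$, and put
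$\delta_1=\delta_0/2$.

Let $\Lambda$ be the Fourier projection onto $\{|\xi|\le K\}$.
This ball contains $Q_0$ if $\lambda_1$ is large. Let
$v(t)\in\Lambda L^2$ solve the linear ordinary differential equation
\[
\partial_tv+i\Lambda\bigl(\tfrac12|D|^2+B\cdot D+V\bigr)v=0,
\qquad v(0)=e^{-ik\cdot x}f,
\]
and define $E(t)f=U_te^{-i\Phi}v(t)$. By \eqref{eqn:gauge},
\begin{equation}\label{eqn:res}
(\partial_t+iP)E(t)f=U_te^{-i\Phi}r,\qquad
r=i(1-\Lambda)(B\cdot D+V)v .
\end{equation}

We estimate $v$ with a weight at the scale $K$. Let $g=\delta'\psi_K$
with $0\le\delta'\le\delta_0$, and let $z=e^{g(D)}v$. Then
\[
\frac12\frac d{dt}\|z\|^2=\im\langle(B^g\cdot D+V^g)z,z\rangle .
\]
We have $\|Dz\|\le K\|z\|$. Also
$|\im\langle\re B\cdot Dz,z\rangle|\le CK\|z\|^2$ by integration by
parts. Hence \eqref{eqn:BV} and \eqref{eqn:conj-1} give
\[
\frac12\frac d{dt}\|z\|^2\le C_2(KM+\delta'K^{1+\sigma})\|z\|^2
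\]
with some $C_2\ge1$. Put $\varepsilon_0=1/(4C_2)$. Since the spectrum
of $v(0)$ lies in $Q_0$, we conclude that
\begin{equation}\label{eqn:v}
\|e^{\delta'\psi_K(D)}v(t)\|\le C\exp(M+\delta'K^\sigma/4)\|f\|
\qquad(0\le t\le\tau).
\end{equation}

Now let $0\le\delta\le\delta_1$. By \eqref{eqn:conj-2},
\begin{equation}\label{eqn:phase}
\|e^{\delta\psi_\lambda(D)}e^{-i\Phi}e^{-\delta\psi_\lambda(D)}\|
\le\exp\bigl(C(M+\delta\lambda^{\sigma-1}K)\bigr).
\end{equation}
On the spectrum of $v$ we have $\psi_\lambda\le\lambda^{\sigma-1}K$,
and $\lambda^{\sigma-1}K\le\lambda^\sigma/K$ by \eqref{eqn:scales}.
Thus \eqref{eqn:phase} and \eqref{eqn:v} with $\delta'=0$ give
\eqref{eqn:short-1}.

On the spectrum of $r$ we have $|\xi|\ge K$, so that
\[
\delta_0\psi_K=\delta_0|\xi|^\sigma
\ge\delta_0K^\sigma/2+\delta\psi_\lambda .
\]
Using \eqref{eqn:conj-1} and \eqref{eqn:v} with $\delta'=\delta_0$,
we obtain
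\begin{align*}
\|e^{\delta\psi_\lambda(D)}r\|
&\le CK^2e^{-\delta_0K^\sigma/2}\|e^{\delta_0\psi_K(D)}v\|\\
&\le CK^2\exp(M-\delta_0K^\sigma/4)\|f\| .
\end{align*}
Both $M$ and $\lambda^{\sigma-1}K=K^\sigma L^{\sigma-1}$ are
$o(K^\sigma)$. Hence \eqref{eqn:res} and \eqref{eqn:phase} give
\eqref{eqn:short-2} with $c_2=\delta_0/8$, provided that $\lambda_1$
is large.
\qed

\section{Proof of Theorem \ref{thm:wp}}\label{sec:wp}

We cut off each approximate solution of Theorem \ref{thm:short} before
its time runs out. The resulting error is large but arrives with a
delay, so a decreasing Gevrey radius absorbs it.

\vspace*{12pt}

\noindent{\it Proof of Theorem \textup{\ref{thm:wp}}.}\enskip
Since $\psi_1(\xi)$ and $|\xi|^\sigma$ differ by at most $1$,
Lemma \ref{lem:conj} shows that $P$ is bounded from $G^s_\mu$ to
$G^s_{\mu'}$ when $\mu'<\mu$ and $\mu$ is small. Put
\[
T_0=\frac{\varepsilon_0}{8(C_1+1)}\le1 .
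\]
We first solve \eqref{eqn:ivp} on $[0,T_0]$ for $u_0\in G^s_{2\rho}$,
where $\rho>0$ is any sufficiently small number. In particular
$2\rho\le\delta_1$.

Let $\lambda_*\ge\lambda_1$ be a large number, to be chosen in terms of
$\rho$. Set
\[
\lambda(k)=\lambda_*+|k|,\qquad
[u]_\mu=\sum_{k\in\Z^n}e^{\mu\lambda(k)^\sigma}\|\Pi_ku\| .
\]
Then $\|u\|_\mu\le C[u]_\mu\le C'\|u\|_{\mu'}$ for $\mu<\mu'$.
When $k$ is given, we write $\lambda=\lambda(k)$ and let $K,M,\tau$ be
the associated scales. By concavity,
$\lambda(l)^\sigma\le\lambda^\sigma+\psi_\lambda(l-k)$. Moreover
$\sum_le^{-\rho\psi_\lambda(l)}\le C_\rho\lambda^n$. It follows that
\begin{equation}\label{eqn:sum}
[u]_\mu\le C_\rho\lambda^ne^{\mu\lambda^\sigma}
\|e^{2\rho\psi_\lambda(D-k)}u\|\qquad(0\le\mu\le\rho),
\end{equation}
where $C_\rho$ does not depend on $k$ or $\lambda_*$.

Take a smooth function $\theta$ with values in $[0,1]$, equal to $1$ on
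$[0,1/2]$ and to $0$ near $[1,\infty)$. With $E(t)$ from
Theorem \ref{thm:short}, put
\[
S_k(t)=\theta(t/\tau)E(t),\qquad R_k(t)=(\partial_t+iP)S_k(t)
\qquad(t\ge0).
\]
Let $\rho(t)=\rho\,(1-t/(2T_0))$ and $0\le t'\le t\le T_0$. The term of
$R_k(t-t')$ containing $\theta'$ vanishes unless $t-t'\ge\tau/2$.
In that case
\[
(\rho(t')-\rho(t))\lambda^\sigma
\ge\frac{\rho\tau\lambda^\sigma}{4T_0}
=2(C_1+1)\frac{\rho\lambda^\sigma}K .
\]
Use \eqref{eqn:sum} and Theorem \ref{thm:short} with $\delta=2\rho$.
For $h\in\Pi_kL^2$ we find
\[
[R_k(t-t')h]_{\rho(t)}
\le C_\rho\lambda^n
\bigl(e^{-c_2K^\sigma}+CKe^{C_1M-2\rho\lambda^\sigma/K}\bigr)
e^{\rho(t')\lambda^\sigma}\|h\| .
\]
By \eqref{eqn:scales}, the expression in parentheses decreases faster
than any power of $\lambda$. We can therefore fix $\lambda_*$ so that,
for all $k$,
\begin{equation}\label{eqn:R}
[R_k(t-t')h]_{\rho(t)}\le\tfrac12[h]_{\rho(t')} .
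\end{equation}
Since $M+\lambda^\sigma/K=o(\lambda^\sigma)$, the estimates
\eqref{eqn:sum} and \eqref{eqn:short-1} also give
\begin{equation}\label{eqn:S}
[S_k(t)h]_{\rho/4}\le C[h]_{\rho/2}
\end{equation}
uniformly in $k$ and $t$.

Let $\mathcal Y$ be the Banach space with norm
$\int_0^{T_0}[f(t)]_{\rho(t)}\,dt$. Define
\begin{align*}
\mathcal Sf(t)&=\sum_k\int_0^tS_k(t-t')\Pi_kf(t')\,dt',\\
\mathcal Rf(t)&=\sum_k\int_0^tR_k(t-t')\Pi_kf(t')\,dt' .
\end{align*}
By \eqref{eqn:R}, the norm of $\mathcal R$ on $\mathcal Y$ is at most
$1/2$. By \eqref{eqn:S}, the first series converges uniformly in
$G^s_{\rho/4}$. Termwise differentiation gives
$(\partial_t+iP)\mathcal Sf=f+\mathcal Rf$ in the sense of
distributions. The constant function $Pu_0$ belongs to $\mathcal Y$.
Hence
\[
u=u_0+\mathcal S(1+\mathcal R)^{-1}(-iPu_0)
\]
solves \eqref{eqn:ivp} on $[0,T_0]$, and
$\|u(t)\|_{\rho/4}\le C\|u_0\|_{2\rho}$. By the equation, $u$ is
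Lipschitz with values in $G^s_{\rho/6}$, and then of class $C^1$ with
values in $G^s_{\rho/8}$.

The time $T_0$ does not depend on $\rho$. Repeating the construction
finitely many times, we reach any $T>0$. The function
$\overline{u(-t)}$ solves the equation with coefficients
$-\overline b$ and $\overline c$, which satisfy (A), so negative times
are covered too.

It remains to prove uniqueness. The adjoint $P^*$ satisfies (A).
Given $t_1$ and $v_1\in G^s$, we can therefore find a $C^1$ function
$v$ with values in $H^2$ such that $\partial_tv+iP^*v=0$ and
$v(t_1)=v_1$. For any solution $u$, the function
$\langle u(t),v(t)\rangle$ is Lipschitz and has derivative zero.
If $u(0)=0$, then $u(t_1)$ is orthogonal to $G^s$ and so vanishes.
\qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

From now on $c=0$. We construct vector fields on $\R^2$ and regard them
as fields $(b_1,b_2,0,\dots,0)$ on $\R^n$ which do not depend on
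$x_3,\dots,x_n$. The line integral along a segment of $\R^n$ equals the
line integral along its projection to $\R^2$, which is no longer.
So it is enough to check (A) in the plane.

We begin by describing a single ring. Let $0<w\le1$ and $K>0$, and let
$L$ be large. These parameters are chosen afresh in each construction.
Put
\[
R=\frac{L^2}w,\qquad
\lambda=\frac{KL}{\sqrt2\,w^2},\qquad
\varepsilon=\frac{w^2}{L^2},\qquad
m=\Bigl(\lambda^2R^2+\frac14\Bigr)^{1/2}.
\]
In each construction $m$ will be a continuous unbounded function of
$L$. We let $L\to\infty$ through values for which $m$ is an integer.
In polar coordinates $(r,\vartheta)$ put $y=(r-R)/w$.
To $W\in C_0^\infty(\R)$ we associate the field
\begin{equation}\label{eqn:ring}
b(x)=\frac{W(y)}{2w^2m}\,(-x_2,x_1).
\end{equation}
On functions $f=r^{-1/2}F(y)e^{im\vartheta}$ in the plane, $P$ acts on
$F$ as
\begin{equation}\label{eqn:radial}
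\frac{\lambda^2}2+\frac{H+W}{2w^2},\qquad
H=-\partial_y^2-K^2Y,\qquad
Y=\frac{1-(1+\varepsilon y)^{-2}}{2\varepsilon}.
\end{equation}
Here $H$ is self-adjoint on $L^2(-1/\varepsilon,\infty)$. The function
$Y$ has the sign of $y$, and $Y=y+O(\varepsilon)$ on bounded subsets of
$\mathbb C$.

Suppose that $W$ is supported in $|y|\le d$, with $\varepsilon d\le1/2$.
A line meets this ring in a set of length at most
$4\sqrt{Rwd}=4L\sqrt d$. Also $R/(2w^2m)\le1/(KL)$. Hence for every
segment $\gamma$ of length $\ell$,
\begin{equation}\label{eqn:ray}
\int_\gamma|b|\le\frac{C\sup|W|}{KL}\min\{\ell,L\sqrt d\}.
\end{equation}
The function $|x|$ is analytic in $|x|\ge1$, with uniform bounds on its
derivatives. Let $W_w(r)=W(r/w)$. By composition,
\begin{equation}\label{eqn:norm}
|b|_{A'}\le\frac C{KL}\,|W_w|_A ,
\end{equation}
where $A'$ and $C$ depend only on $A$ and $s$. We shall also use that,
for $s'<s$,
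\begin{equation}\label{eqn:narrow}
|W^{(j)}|\le C^{j+1}j!^{s'}\ \ (j\ge0)
\quad\Longrightarrow\quad
|W_w|_1\le C\exp(C'w^{-1/(s-s')}).
\end{equation}
We fix a function $\chi$ in $\bigcap_{s'>1}\mathcal B^{s'}$, with values
in $[0,1]$, equal to $1$ on $[-3,3]$ and supported in $(-4,4)$.

The proof of Theorem \ref{thm:sharp} rests on two statements. The first
produces rings with strong amplification.

\begin{proposition}\label{prop:ring}
Let $n=2$ and $s=s_*<\infty$. There are $A,C,\rho>0$ with the following
property. For every $N>0$ there are fields \eqref{eqn:ring}, with
$\lambda$ arbitrarily large, such that $|b|_A\le C$ and
\begin{equation}\label{eqn:ring-1}
\int_\gamma|\im b|\le C(1+\ell)^\kappa,\qquad
\int_\gamma|b|\le C(1+\ell)^\beta
\end{equation}
for all segments $\gamma$ of length $\ell$. Each of them admits a
solution $u$ of angular momentum $m$, with $u(0)=f\ne0$, such that
\begin{equation}\label{eqn:ring-2}
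\|f\|_\rho\le e^{C\lambda^\sigma}\|f\|,\qquad
\|u(t)\|\ge\tfrac12e^{N\lambda^\sigma t}\|f\|\quad(0\le t\le1).
\end{equation}
\end{proposition}

The second puts infinitely many rings together. Let $X$ be either
$G^s_\rho$, with $\|\cdot\|_{(j)}=\|\cdot\|_\rho$ for all $j$, or
$H^\infty$, with $\|\cdot\|_{(j)}$ the norm of $H^j$.

\begin{lemma}\label{lem:glue}
Suppose that for each integer $j\ge1$ there are fields \eqref{eqn:ring}
and planar solutions $u$ of angular momentum $m$, with $0\ne u(0)\in X$,
for which
\[
\sup_{0\le t\le1/j}\|u(t)\|\big/\|u(0)\|_{(j)}
\]
is arbitrarily large. Suppose that $|b|_A\le C$ for all these fields.
Let $n\ge2$. Then there is a sum $b$ of translates of such fields, with
disjoint supports, such that
\begin{enumerate}
\item[\textup{(1)}] no line in $\R^2$ meets three of the supports;
\item[\textup{(2)}] for some $u_0\in X$, the problem \eqref{eqn:ivp} in
$\R^n$ has no solution on any $[0,T]$.
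\end{enumerate}
\end{lemma}

\noindent{\it Proof of Theorem \textup{\ref{thm:sharp}}.}\enskip
The classes $\mathcal B^s$ and $G^s$ increase with $s$, so we may take
$s=s_*$. Proposition \ref{prop:ring} with $N=j(C+1)$ gives the
hypothesis of Lemma \ref{lem:glue} for $X=G^s_\rho$. The resulting field
belongs to $\mathcal B^s$ and satisfies \eqref{eqn:ring-1} with the
constant $2C$. Hence it satisfies (A).
\qed

\vspace*{12pt}

\noindent{\it Proof of Lemma \textup{\ref{lem:glue}}.}\enskip
Say that a field is \emph{$j$-bad with datum $f$} if \eqref{eqn:ivp} in
$\R^n$ with $u_0=f$ has no solution on $[0,1/j]$ bounded in $L^2$ by
$j\|f\|_{(j)}$.

For a field \eqref{eqn:ring}, the component of angular momentum $m$ of
any solution solves a Schr\"odinger equation with the bounded potential
$W/(2w^2)$. It is therefore determined by its initial value. If $n>2$,
we multiply the given planar solutions by a fixed free solution in the
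other variables, with Gaussian data. The hypothesis then gives, for each
$j$, a field $b^{(j)}$ of the form \eqref{eqn:ring} which is $j$-bad
with some datum $f_j\in X$.

There is a closed disc $\Delta_j$ of radius at least $1$, containing the
support of $b^{(j)}$, such that every field equal to $b^{(j)}$ on
$\Delta_j$ is $j$-bad with datum $f_j$. Otherwise we could let the
radius tend to infinity and take a weak-$*$ limit in
$L^\infty((0,1/j);L^2)$ of the corresponding solutions. Testing against
$C_0^\infty([0,1/j)\times\R^n)$ shows that the limit solves the problem
for $b^{(j)}$ with datum $f_j$. It obeys the same bound, which is a
contradiction.

We translate the discs one after another, keeping their projections to
the first axis disjoint. The lines which meet two of the first $j$
translated discs then have bounded slopes. Thus they lie in a set
$|x_2|\le C_j(1+|x_1|)$, and we place the next disc outside this set.
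Let $b$ be the sum of the translated fields. It satisfies (1).
Since the norms are translation invariant, $b$ is $j$-bad for every $j$,
with a translate of $f_j$ as datum.

Let $Z_j$ be the set of $u_0\in X$ for which there is a solution on
$[0,1/j]$ bounded by $j$. It is convex and symmetric, and it is closed
by weak-$*$ compactness. If (2) fails, these sets cover the Fr\'echet
space $X$. By Baire's theorem some $Z_j$ contains a set
$\{\|u_0\|_{(i)}\le1/i\}$. Then every $u_0\in X$ has a solution on
$[0,1/j]$ bounded by $ij\|u_0\|_{(i)}$. This is impossible because $b$
is $ij$-bad.
\qed

\vspace*{12pt}

\noindent{\it Proof of Proposition \textup{\ref{prop:ring}} when
$\kappa\le\beta^2$.}\enskip
Here $\beta>0$ and $\sigma=(\beta+\kappa)/(1+\beta)$. Fix a small
$d\in(0,1)$, and take $w=1$, $K=L^\beta$ and
\[
W=K^2\chi(y)(Y+y^2)+i\Gamma\chi(y/d),\qquad
\Gamma=KL\,(L\sqrt d)^{\kappa-1}.
\]
We let $L$ be large in terms of $d$. Constants without a subscript do
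not depend on $d$.

Apply \eqref{eqn:ray} separately to the real and imaginary parts. We get
\begin{align*}
\int_\gamma|\re b|&\le CL^{\beta-1}\min\{\ell,L\}\le C\ell^\beta,\\
\int_\gamma|\im b|&\le C(L\sqrt d)^{\kappa-1}\min\{\ell,L\sqrt d\}
\le C\ell^\kappa .
\end{align*}
By \eqref{eqn:norm} and \eqref{eqn:narrow},
$|b|_A\le CL^{\beta-1}+C_dL^{\kappa-1}\le C$, with $A$ independent
of $d$.

Put $F=\chi(2y)e^{-Ky^2/2}$. On $|y|\le3d$ we have
$H+W=-\partial_y^2+K^2y^2+i\Gamma$. Hence, for some $c_d>0$,
\[
\|(H+W-K-i\Gamma)F\|\le C_de^{-c_dK}\|F\| .
\]
Since $\im W\le\Gamma$, we have $\|e^{-it(H+W)/2}\|\le e^{\Gamma t/2}$
for $t\ge0$. Duhamel's formula gives
\[
\|e^{-it(H+W)/2}F-e^{-it(K+i\Gamma)/2}F\|
\le\tfrac12e^{\Gamma t/2}\|F\|\qquad(0\le t\le1).
\]
By \eqref{eqn:radial}, the solution with datum
$f=r^{-1/2}Fe^{im\vartheta}$ satisfies
$\|u(t)\|\ge\frac12e^{\Gamma t/2}\|f\|$. Now
\[
\Gamma=d^{(\kappa-1)/2}L^{\beta+\kappa}
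\ge d^{(\kappa-1)/2}\lambda^\sigma .
\]
This gives the second estimate in \eqref{eqn:ring-2} if $d$ is small in
terms of $N$.

On a complex polydisc of small radius $\eta$ about a point of the
support of $f$, the function $r^{-1/2}e^{-Ky^2/2}e^{im\vartheta}$ is
holomorphic and bounded by $CR^{-1/2}e^{C\lambda\eta}$. Apply Cauchy's
estimate with $\eta$ a small multiple of $\min\{1,j/\lambda\}$. It shows
that the derivatives of order $j\ge1$ are bounded by
$C^{j+1}R^{-1/2}\max\{j,\lambda\}^j$. We have
$\lambda^j\le j!^se^{s\lambda^\sigma}$, and the support of $f$ has area
$O(R)$. By Leibniz' rule,
\[
\|\partial^\alpha f\|\le C^{|\alpha|+1}|\alpha|!^se^{s\lambda^\sigma}.
\]
Thus $\|f\|_\rho\le Ce^{s\lambda^\sigma}$ for a fixed small $\rho$.
As $\|f\|\ge C^{-1}K^{-1/4}$, the first estimate in \eqref{eqn:ring-2}
follows.
\qed

\vspace*{12pt}

In the remaining case we join two exact solutions and read off the
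coefficient from the equation, as in the non-uniqueness constructions of
Pli\'s \cite{Pl}. We use the following classical facts on Airy functions
\cite[Chapter 11]{Ol}. As $x\to\infty$ in $|\arg x|\le\pi/6$,
\begin{equation}\label{eqn:airy-1}
\frac{\Ai'(x)}{\Ai(x)}\sim-\sqrt x,\qquad
\frac{\Bi'(x)}{\Bi(x)}\sim\sqrt x,\qquad
\frac{\Ai(x)}{\Bi(x)}\to0 .
\end{equation}
The functions $\mathcal A_\pm(\zeta)=(\Ai\mp i\Bi)(-K^{2/3}\zeta)$ solve
$\mathcal A''=-K^2\zeta\mathcal A$. As $K\to\infty$,
\begin{equation}\label{eqn:airy-2}
\mathcal A_\pm(\zeta)=\pi^{-1/2}K^{-1/6}\zeta^{-1/4}
e^{\pm i(\frac23K\zeta^{3/2}-\frac\pi4)}\bigl(1+O(K^{-1})\bigr)
\end{equation}
uniformly on compact subsets of $\re\zeta>0$.

\vspace*{12pt}

\noindent{\it Proof of Proposition \textup{\ref{prop:ring}} when
$\kappa>\beta^2$.}\enskip
Here $\kappa=s^{-2}$. Fix a small $w$, and put
\[
M=L^\kappa,\qquad K=wM^s,\qquad h=M/K .
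\]
As $L\to\infty$ we have $M,K\to\infty$, $h\to0$ and $\varepsilon/h\to0$.
We let $L$ be large in terms of $w$. Constants without a subscript do
not depend on $w$. We shall choose $W$ so that $iKM$ is an eigenvalue of
$H+W$.

Put
\[
W_1=K^2\chi(y)(Y-y),\qquad W_0=W_1+2iKM\chi(y),
\]
and consider the equations
\[
F_\nu''=V_\nu F_\nu,\qquad V_\nu=-K^2Y+W_\nu-iKM\qquad(\nu=0,1).
\]
For $|y|\ge4$ they reduce to Bessel's equation. Let
$\mu^2=\lambda^2+iKM/w^2$ with $\im\mu>0$. Let $F_0$ be the solution
equal to $\sqrt r\,J_m(\mu r)$ for $y\le-4$. Let $F_1$ be the solution
equal to $\sqrt r\,H^{(1)}_m(\mu r)$ for $y\ge4$; it decays
exponentially. We have $\re V_0>0$ for $y<0$, and $\im V_1<0$.
Integrating
$(F_\nu'\overline{F_\nu})'=|F_\nu'|^2+V_\nu|F_\nu|^2$ from the
respective endpoints, we get
\begin{equation}\label{eqn:sign}
\re(F_0'\overline{F_0})(-3)>0,\qquad
\im(F_1'\overline{F_1})(3)>0 .
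\end{equation}

On $[-3,3]$ we have $V_0=-K^2(y-ih)$ and $V_1=-K^2(y+ih)$. Write
$F_0=p_++p_-$ there, where $p_+$ and $p_-$ are multiples of $\Ai$ and
$\Bi$ at the point $-K^{2/3}(y-ih)$. By \eqref{eqn:airy-1},
$p_\pm'=\pm K\sqrt3(1+o(1))p_\pm$ at $y=-3$. So \eqref{eqn:sign} gives,
at this point,
\[
|p_+|^2-|p_-|^2+o(1)(|p_+|^2+|p_-|^2)>0 ,
\]
and hence $|p_-|\le2|p_+|$. The coefficient of $\Bi$ is therefore $o(1)$
times that of $\Ai$. After normalization,
\[
F_0=(\mathcal A_++\gamma_0\mathcal A_-)(y-ih),\qquad\gamma_0=1+o(1).
\]
The same argument applies to $F_1$ at $y=3$, where the logarithmic
derivatives of $\mathcal A_\pm$ are $\pm iK\sqrt3(1+o(1))$. After
normalization it gives
\[
F_1=(\mathcal A_++\gamma_1\mathcal A_-)(y+ih),\qquad
|\gamma_1\mathcal A_-(3+ih)|\le2|\mathcal A_+(3+ih)| .
\]

Write $F_0=(1+q_0)\mathcal A_+(y-ih)$ and
$F_1=(1+q_1)\mathcal A_+(y+ih)$. If $\frac12\le\re\zeta\le4$ and
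$|\im\zeta|\le2h$, then \eqref{eqn:airy-2} gives
\[
|\mathcal A_-(\zeta)/\mathcal A_+(\zeta)|
=\exp\bigl(2K\sqrt{\re\zeta}\,\im\zeta+o(M)\bigr).
\]
Since $2(\sqrt3-\frac{11}{10}\sqrt2)>\frac14$, we obtain
$|q_0|,|q_1|\le e^{-M/4}$ in the complex $h/10$-neighborhood of $[1,2]$.
Recall that $1/h=wM^{s-1}$. By Cauchy's estimate, on $[1,2]$,
\begin{equation}\label{eqn:tail}
|\partial_y^j\log(1+q_\nu)|
\le2e^{-M/4}j!\,(10wM^{s-1})^j\le2(Cw)^jj!^s .
\end{equation}
In particular $F_0$ and $F_1$ have no zeros on $[1,2]$. Put there
\[
p=\frac{F_1'}{F_1}-\frac{F_0'}{F_0}
=p_*+\partial_y\log(1+q_1)-\partial_y\log(1+q_0),
\]
where $p_*$ is the difference of the values of
$\mathcal A_+'/\mathcal A_+$ at $y+ih$ and $y-ih$. By
\eqref{eqn:airy-2}, $p_*$ is holomorphic and $O(Kh)=O(M)$ in a fixed
complex neighborhood of $[1,2]$.

Take $\theta\in\bigcap_{s'>1}\mathcal B^{s'}$ equal to $0$ near
$(-\infty,1]$ and to $1$ near $[2,\infty)$. Let $F=F_0$ for $y\le1$.
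Continue $F$ to $[1,2]$ by the equation $F'/F=F_0'/F_0+\theta p$, and
then to $y\ge2$ as a multiple of $F_1$. Computing
$F''/F=(F'/F)'+(F'/F)^2$, we find $(H+W)F=iKM\,F$ with
\[
W=(1-\theta)W_0+\theta W_1+\theta'p-\theta(1-\theta)p^2 .
\]
This function is supported in $[-4,4]$, and
\[
|W|\le C(K^2\varepsilon+KM+M^2)\le CKM .
\]
By \eqref{eqn:ray},
$\int_\gamma|b|\le CL^{\kappa-1}\min\{\ell,L\}\le C\ell^\kappa$,
which gives \eqref{eqn:ring-1}.

We next estimate $W/(KM)$ as a function of $r$. The factors containing
$q_\nu$ are controlled by \eqref{eqn:tail}, in which the powers of $w$
cancel the change of scale. All other factors are controlled by
\eqref{eqn:narrow}. With \eqref{eqn:norm} we get
$|b|_A\le C_wM/L\le1$, where $A$ does not depend on $w$.

The function $f=r^{-1/2}Fe^{im\vartheta}$ belongs to $H^\infty(\R^2)$.
It satisfies $Pf=zf$ with $z=\mu^2/2$, and $|z|\le\lambda^2$. Since
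$L^\sigma=M^s$, we have $\lambda^\sigma\le w^{-\sigma}M^{s+1}$, so
\[
\im z=\frac{M^{s+1}}{2w}\ge\frac12w^{\sigma-1}\lambda^\sigma .
\]
If $w$ is small in terms of $N$, then $u=e^{-izt}f$ satisfies the second
estimate in \eqref{eqn:ring-2}.

Finally let $\rho=\delta_0$ be given by Lemma \ref{lem:conj} for the
above $A$. For $J>0$ put $g=\min\{\rho\psi_1,J\}$ and $v=e^{g(D)}f$.
The equation $\frac12|D|^2v=zv-b^g\cdot Dv$ and \eqref{eqn:conj-1} give
$\||D|^2v\|\le8\lambda^2\|v\|$ for large $\lambda$. Hence the part of
$v$ with frequencies $|\xi|>4\lambda$ has norm at most $\|v\|/2$, and
\[
\|v\|\le2e^{\rho(4\lambda)^\sigma}\|f\| .
\]
Letting $J\to\infty$, we obtain the first estimate in
\eqref{eqn:ring-2}.
\qed

\section{Proof of Theorem \ref{thm:sobolev}}\label{sec:sobolev}

We keep the notation of \eqref{eqn:ring} and \eqref{eqn:radial}.
This time $K$ and $W$ are fixed and the width $w$ tends to zero.

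\begin{lemma}\label{lem:gain}
There exist $K>0$, a purely imaginary function
$W\in C_0^\infty(\R)\cap\mathcal B^{5/4}$, and a closed disc $\Delta$ in
the open upper half-plane such that $H+W$ has an eigenvalue in $\Delta$
whenever $\varepsilon$ is small enough.
\end{lemma}

\noindent{\it Proof of Theorem \textup{\ref{thm:sobolev}}.}\enskip
Take $K$ and $W$ from Lemma \ref{lem:gain}, and put
$w=(\log L)^{-2/3}$. The field \eqref{eqn:ring} is purely imaginary.
By \eqref{eqn:ray}, the integrals of $|b|$ along lines in $\R^2$ are
bounded independently of $L$. By \eqref{eqn:norm} and
\eqref{eqn:narrow} with $s=2$ and $s'=5/4$,
\[
|b|_A\le CL^{-1}\exp\bigl(C(\log L)^{8/9}\bigr)\le1
\]
for large $L$.

By \eqref{eqn:radial} and Lemma \ref{lem:gain}, $P$ has a planar
eigenfunction $f$ of angular momentum $m$ whose eigenvalue $z$ satisfies
\[
|z|\le\lambda^2\le L^4,\qquad \im z\ge C^{-1}(\log L)^{4/3}.
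\]
The equation $\frac12|D|^2f=zf-b\cdot Df$ gives, by induction,
$\|f\|_{H^j}\le C_jL^{4j}\|f\|$. So for each fixed $j$,
\[
\|e^{-iz/j}f\|\big/\|f\|_{H^j}\to\infty\qquad(L\to\infty).
\]
Lemma \ref{lem:glue} with $X=H^\infty$ now gives the field and the
initial datum. The integral bounds follow because a line in $\R^2$ meets
at most two of the rings.
\qed

\vspace*{12pt}

\noindent{\it Proof of Lemma \textup{\ref{lem:gain}}.}\enskip
Let $H_0=-\partial_y^2$ on $L^2(\R)$. For $a=1-i\sqrt2$, the function
$F=(\cosh y)^{-a}$ belongs to $H^2$ and satisfies
\[
-F''-\frac{a(a+1)}{\cosh^2y}F=-a^2F .
\]
Here $-a(a+1)=3\sqrt2\,i$ and $-a^2=1+2\sqrt2\,i$. The potential is
relatively compact, so this eigenvalue is isolated. It therefore
persists under small bounded perturbations. We fix $d$ so large that,
for
\[
W=3\sqrt2\,i\,\chi(y/d)\cosh^{-2}y ,
\]
the operator $H_0+W$ has an isolated eigenvalue $\zeta_0$ with
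$\im\zeta_0>0$. Let $\Delta$ be a closed disc about $\zeta_0$ in the
upper half-plane which contains no other eigenvalue.

Let $I=[-4d,4d]$. On $L^2(I)$ consider the holomorphic families
\[
T_0(\zeta)=1+W(H_0-\zeta)^{-1}1_I,\qquad
T(\zeta)=1+W(H-\zeta)^{-1}1_I .
\]
They are compact perturbations of the identity. They fail to be
invertible exactly at the eigenvalues of $H_0+W$ and $H+W$,
respectively.

Put $\eta(y)=\chi(Ky)$. If $K$ is small, then $\eta=1$ on $I$. If
$\varepsilon$ is small in terms of $K$, then $|Y|\le8/K$ on the support
of $\eta$. Thus
\[
\eta H_0-H\eta=2\eta'\partial_y+\eta''+K^2Y\eta
\]
has norm $O(K)$ from $H^2$ to $L^2$. From the identity
\[
(H-\zeta)^{-1}\eta-\eta(H_0-\zeta)^{-1}
=(H-\zeta)^{-1}(\eta H_0-H\eta)(H_0-\zeta)^{-1}
\]
and the self-adjointness of $H$, we get $\|T-T_0\|\le CK$ on $\Delta$.

For small $K$ it follows that $\|T^{-1}\|\le C'$ on $\partial\Delta$,
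with $C'$ independent of $K$ and $\varepsilon$. Suppose that $H+W$ has
no eigenvalue in $\Delta$. Then $\|T(\zeta_0)^{-1}\|\le C'$ by the
maximum principle. If $CC'K<1$, this makes $T_0(\zeta_0)$ invertible,
which is a contradiction.
\qed

\end{document}
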